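\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\P{{\mathrm P}}
\def\E{{\mathrm E}}
\def\RR{{\mathrm R}}
\def\LE{{\mathrm{LE}}}
\def\sE{{\cal E}}
\def\sW{{\cal W}}
\def\W{{\mathsf W}}
\def\T{{\mathsf T}}
\def\I{{\mathbf 1}}
\def\dimh{{\rm dim}_{_{\rm H}}}
\def\dimp{{\rm dim}_{_{\rm P}}}

\begin{document}

\title{The Range of a Transient Markov Chain\\ and a Conjecture of Diaconis and Freedman}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X=\{X_n, n\ge 0\}$ be a transient Markov chain on a countable set or, more generally, a transient partially exchangeable sequence. Let $M(x,y)$ be the total number of jumps of $X$ from $x$ to $y$, so that $M$ is the range of $X$ viewed as a directed multigraph. It is proved that $M$ generates the partially exchangeable $\sigma$-field of $X$, as conjectured by Diaconis and Freedman in 1980. We identify the conditional law of $X$ given $M$ and determine all extreme transient partially exchangeable laws, which extends de Finetti's theorem for Markov chains to the transient case. Furthermore, the range is always a recurrent graph, and the loop-erasures of all time shifts of $X$ eventually coincide. The last statement answers a question of Lyons, Peres and Schramm. Consequences for random conductance models and Bouchaud's trap model in arbitrary transient environments are also given.
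\end{abstract}

{\sc Running head}: The Range of a Transient Markov Chain\\

{\sc 2020 AMS Classification numbers}: 60J10, 60G09, 60K37, 05C81.

\section{Introduction}\label{sec:Intro}

The range of a transient random walk is a basic example of a random discrete fractal. Barlow and Taylor \cite{BT92} computed its discrete Hausdorff and packing dimensions for strictly stable walks. Xiao and Zheng \cite{XZ13} showed that both dimensions equal 2 for the walk among i.i.d.\ conductances $\mu_e\ge1$ in $\Z^d$, $d\ge3$, and for Bouchaud's trap model. In these models the large scale size of the range does not depend on the environment. The proofs, including that of the zero-one law, rest on heat kernel bounds and a Harnack inequality, and Xiao and Zheng point out that the bounds can fail when small conductances are allowed. For arbitrary conductances no formula for the dimension can hold, since the walk can be made to follow any given self-avoiding path. One may still ask what is true of the range in every environment, and how much of the walk can be recovered from it.

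In this paper we find, for every transient Markov chain, the conditional law of the path given its range, where each directed bond of the range is recorded with its multiplicity. The answer does not depend on the transition probabilities. It settles a conjecture of Diaconis and Freedman \cite{DF80} and a question of Lyons, Peres and Schramm \cite{LPS03}.

To be precise, let $S$ be a countable set, let $o\in S$, and let $X=\{X_n,n\ge0\}$ be a random sequence in $S$ with $X_0=o$. The \emph{transition counts} of a finite or infinite path form the array whose $(x,y)$ entry is the number of its jumps from $x$ to $y$. We write $M_n$ for the transition counts of $(X_0,\ldots,X_n)$ and $M$ for those of $X$. The sequence $X$ is \emph{partially exchangeable} if any two finite paths from $o$ with the same transition counts are equally likely to be an initial segment of $X$. Markov chains have this property. So do their mixtures, such as random walks in random environment under the annealed law. We call $X$ \emph{transient} if a.s.\ it visits every state finitely often. Let
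\[
\RR=\{X_n:n\ge0\},\qquad \sE_n=\sigma(M_n,X_n,X_{n+1},\ldots),\qquad \sE=\bigcap_{n\ge0}\sE_n .
\]
The \emph{partially exchangeable $\sigma$-field} $\sE$ consists of the events that are unaffected when an initial segment of the path is replaced by another one with the same transition counts. It contains the tail $\sigma$-field of $X$ and $\sigma(M)$.

Diaconis and Freedman \cite{DF80} proved that a partially exchangeable sequence which returns to $o$ infinitely often is a mixture of Markov chains. This fails for transient sequences. For transient Markov chains they conjectured that $\sE$ is generated by $M$; see also James, Lyons and Peres \cite{JLP08} for the formulation used here. James and Peres \cite{JP96} proved the conjecture for chains with infinitely many cut times, that is, times at which the past and the future of the path are disjoint. They verified this condition for transient random walks on $\Z^d$. However, there may be only finitely many cut times, even for a birth and death chain \cite{JLP08} or for simple random walk on a graph of bounded degree (Benjamini, Gurel-Gurevich and Schramm \cite{BGS11}). The strongest earlier result known to us is due to Halberstam and Hutchcroft \cite{HH23}. They obtain infinitely many cut times, and hence the conjecture, when the Green's function decays fast enough along the path.

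Our first theorem needs no such condition, and does not use the Markov property.

\begin{theorem}\label{Th:DF}
Let $X$ be transient and partially exchangeable. Then $\sE=\sigma(M)$ up to null sets. In particular, the Diaconis--Freedman conjecture holds for every transient Markov chain.
\end{theorem}

We next describe the law of $X$ given $M$. For an array $m:S\times S\to\{0,1,2,\ldots\}$ put $m(x)=\sum_y m(x,y)$ and $\RR_m=\{x:m(x)>0\}$. We call $m$ a \emph{flow} if
\begin{equation}\label{Eq:flow}
m(x)=\I_{\{x=o\}}+\sum_y m(y,x)<\infty\qquad\hbox{for all }x\in S,
\end{equation}
and every point of $\RR_m$ can be reached from $o$ by jumps $(x,y)$ with $m(x,y)>0$. The transition counts of a transient path from $o$ form a flow. A flow defines a Markov kernel on $\RR_m$ and its Green's function,
\[
q_m(x,y)=\frac{m(x,y)}{m(x)},\qquad G_m(x,y)=\sum_{k\ge0}q_m^k(x,y).
\]

Let $\sW_m(x)$ be the set of words of length $m(x)$ in which each letter $y\in S$ occurs $m(x,y)$ times. A family of words $w_x\in\sW_m(x)$ defines a path, its \emph{tour}: start at $o$ and, on the $j$th visit to $x$, jump to the $j$th letter of $w_x$. By \eqref{Eq:flow} the tour makes at most $m(x)$ visits to $x$. Hence it never runs out of letters, although it may leave some unread.

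Draw an \emph{arrow} from $x$ to the last letter $a(x)$ of $w_x$. The \emph{past} of $x$ is the set of points from which $x$ is reached by following zero or more arrows. For a finite set $K\subset\RR_m$, call $(w_x)_{x\in K}$ \emph{acyclic} if from every point of $K$ the arrows lead out of $K$. Let $\W_{m,K}$ be the uniform distribution on acyclic families. As $K$ increases to $\RR_m$, these measures converge to a limit $\W_m$ (Lemma \ref{Lem:wired}), under which the arrows form the wired spanning forest of $q_m$. Let $\T_m$ be the law of the tour under $\W_m$.

We call a flow $m$ \emph{admissible} if
\begin{itemize}
\item[(A1)] $G_m(o,x)=m(x)$ for all $x\in\RR_m$;
\item[(A2)] $\W_m$-a.s., every point has a finite past.
\end{itemize}

\begin{theorem}\label{Th:deFinetti}
The following statements hold.
\begin{itemize}
\item[(i)] If $X$ is transient and partially exchangeable, then $M$ is a.s.\ admissible, and the conditional law of $X$ given $\sE$ is $\T_M$.
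\item[(ii)] If $m$ is admissible, then $\T_m$ is the unique partially exchangeable law under which $M=m$ a.s.
\end{itemize}
Consequently, $\rho\mapsto\int\T_m\,\rho(dm)$ is a bijection from the probability measures on admissible flows onto the transient partially exchangeable laws. The extreme laws are exactly the $\T_m$ with $m$ admissible.
\end{theorem}

This description has consequences for the geometry of the range. The \emph{loop-erasure} of a transient path is the self-avoiding path $(u_0,u_1,\ldots)$ in which $u_0$ is the starting point and $u_{j+1}$ is the state that follows the last visit to $u_j$. We denote it by $\LE(\cdot)$.

\begin{theorem}\label{Th:range}
Let $X$ be transient and partially exchangeable.
\begin{itemize}
\item[(i)] Almost surely, for every $k$, the paths $\LE(X)$ and $\LE(X_k,X_{k+1},\ldots)$ become equal after finitely many initial terms are deleted from each.
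\item[(ii)] Given $M$, the path $\LE(X)$ is distributed as the loop-erasure of the Markov chain with kernel $q_M$ started at $o$.
\item[(iii)] Almost surely, the network on $\RR$ with conductances $M(x,y)+M(y,x)$ is recurrent. So is the undirected graph formed by the bonds that $X$ crosses.
\end{itemize}
\end{theorem}

Lyons, Peres and Schramm \cite[Section 6]{LPS03} asked whether (i), with $k=1$, holds for every transient Markov chain. They noted that it does when there are infinitely many cut times. For reversible Markov chains, (iii) is the theorem of Benjamini, Gurel-Gurevich and Lyons \cite{BGL07}. It says that the range is never more than two-dimensional in the spectral sense: return probabilities on it cannot be $O(n^{-s/2})$ with $s>2$.

\begin{remark}\label{Rmk}
(i) If some state is visited infinitely often with positive probability, then after conditioning on this event and on the path up to the first visit, the theorem of \cite{DF80} applies to the rest of the path. Theorem \ref{Th:deFinetti} covers the only remaining case. Fixing $X_0$ is no restriction, since \eqref{Eq:flow} shows that $M$ determines the starting point.

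(ii) Condition (A1) is a recurrence condition. Consider the backward walk, which jumps from $y$ to $x$ with probability $m(x,y)/m(y)$, and is therefore killed with probability $1/m(o)$ at each visit to $o$. Reversing paths shows that $G_m(o,y)/m(y)$ is the probability that this walk, started at $y$, is eventually killed. So (A1) holds if and only if the backward walk reaches $o$ a.s.\ from every point.

(iii) Neither condition implies the other. Let $S=\{0,1,\ldots\}$, $o=0$, $m(j,j+1)=n_j+1$ and $m(j+1,j)=n_j$. All arrows point to the right, so (A2) holds. The survival probability of the backward walk is the largest $[0,1]$-valued solution of $(n_j+1)\psi(j)=n_j\psi(j+1)$, $j\ge0$. Hence $m$ is admissible if and only if $\sum_j(1+n_j)^{-1}=\infty$. On the other hand, let $S=\Z$, $m(j,j+1)=1$ for all $j$, and $m(j+1,j)=1$ for $j<0$. Then (A1) holds, but $\W_m$-a.s.\ all arrows point to the right, so (A2) fails.

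(iv) Kaimanovich asked when the events invariant under all finite permutations of a transient chain are generated by the numbers of visits to the states; see \cite{JLP08}. Theorem \ref{Th:DF} answers this for the chain of transitions $(X_n,X_{n+1})$. We do not settle his question for general chains.
\end{remark}

The proofs replace cut times by random sets. By the BEST theorem \cite{AEB51}, given $\sE_n$ the last exits of $(X_0,\ldots,X_n)$ form a weighted spanning tree of $M_n$. This connection is classical for finite sequences; see Whittle \cite{W55} and Zaman \cite{Z84}. The difficulty is that the tree might remember how $M_n$ differs from $M$ far from $o$. However, the past of $x$ in the tree consists of points seen before the last visit to $x$, so it stays bounded as $n\to\infty$. Exploring the tree from outside therefore leaves a large unexplored set which no arrow enters. On that set the conditional law is exactly $\W_{M,K}$. Strong Markov properties of this kind are familiar for uniform spanning forests; see, e.g., Hutchcroft and Nachmias \cite{HN17}. To obtain (A1) and Theorem \ref{Th:range} we apply, inside the same set, the rotor-router bijection of Holroyd et al.\ \cite{HLMPPW08}. Chan \cite{C19,C21} used this bijection to compare rotor walks started from the wired spanning forest with the Green's function.

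We also return to the models of \cite{XZ13}. Let $\mu=\{\mu_e\}$ be any nonnegative conductances on the nearest neighbor bonds of $\Z^d$. Let $\P^\mu_x$ be the law of the chain started at $x$ that jumps from $y$ to $z$ with probability $\mu_{yz}/\sum_{z'}\mu_{yz'}$. This is the jump chain of both the variable speed and the constant speed random walk. When $\mu_{yz}=\kappa_y^a\kappa_z^a$, it is the jump chain of Bouchaud's trap model. Call $\mu$ \emph{transient} if the chain started at $0$ is well defined and transient. We write $\dimh$ and $\dimp$ for the discrete Hausdorff and packing dimensions of \cite{BT92}.

\begin{theorem}\label{Th:RCM}
Let $\mu$ and $\mu'$ be transient.
\begin{itemize}
\item[(i)] The total variation distance between $\P_0^\mu$ and $\P_0^{\mu'}$ equals that between the corresponding laws of $M$.
\item[(ii)] Under $\P_0^\mu$, the dimensions $\dimh\LE(X)$ and $\dimp\LE(X)$ are a.s.\ equal to measurable functions of the set $\RR$. They are a.s.\ constant if all bounded harmonic functions on the cluster of $0$ are constant.
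\end{itemize}
\end{theorem}

In the two models treated in \cite{XZ13}, the last hypothesis holds for almost every environment, by the Harnack argument in Sections 3.4 and 4 of that paper.

Theorems \ref{Th:DF}--\ref{Th:range} are proved in Section 3 and Theorem \ref{Th:RCM} in Section 4. Throughout, a point $x$ with $m(x)=0$ carries the empty word and has no arrow. An arrow from a point to itself counts as a cycle. We write $\W(f)$ for the integral of $f$ with respect to a measure $\W$.

\section{Preliminaries}

This section contains the two classical combinatorial facts that we use, and the construction of $\W_m$.

\subsection{Exit words and the BEST theorem}

The \emph{exit word} of a path at $x$ lists, in order, the states to which the path jumps from $x$. A path from $o$ is the tour of its exit words. For these words, $a(x)$ is the destination of the last jump from $x$. Hence, for a transient path, and for a finite path when $x$ is not its endpoint,
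\begin{equation}\label{Eq:order}
\hbox{the last visit to $a(x)$ comes after the last visit to $x$.}
\end{equation}

The definition of $\W_{m,K}$ makes sense for any array $m$ with $0<m(x)<\infty$ on the finite set $K$, provided that an acyclic family exists. It depends only on the rows $m(x,\cdot)$, $x\in K$.

The following form of the BEST theorem is proved in the Appendix for the reader's convenience. Note that the transition counts of a finite path from $o$ determine its endpoint and the set of points it visits.

\begin{lemma}\label{Lem:BEST}
Let $c$ be the transition counts of a finite path from $o$ to $z$, and let $U$ be the set of points of this path other than $z$. Taking exit words is a bijection from the paths that start at $o$ and have transition counts $c$ onto the families $w_x\in\sW_c(x)$, $x\in U\cup\{z\}$, whose restriction to $U$ is acyclic.
\end{lemma}

Let $X$ be partially exchangeable. Two paths of length $n$ with the same transition counts remain equally likely when the same continuation is appended to both. So, given $\sE_n$, the path $(X_0,\ldots,X_n)$ is uniform among the finitely many paths from $o$ with transition counts $M_n$. The set $U_n=\{X_0,\ldots,X_n\}\setminus\{X_n\}$ is $\sE_n$-measurable, and Lemma \ref{Lem:BEST} gives the following.

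\begin{lemma}\label{Lem:finite}
Given $\sE_n$, the exit words of $(X_0,\ldots,X_n)$ at the points of $U_n$ have law $\W_{M_n,U_n}$.
\end{lemma}

\subsection{The wired measure}

Let $m$ be a flow. Equation \eqref{Eq:flow} reads $m(y)=\I_{\{y=o\}}+\sum_xm(x)q_m(x,y)$, and iterating it gives $G_m(o,y)\le m(y)$. Since $y$ can be reached from $o$, it follows that $G_m(x,y)\le G_m(y,y)<\infty$ for all $x,y\in\RR_m$. Thus the $q_m$-chain is transient.

For finite $K\subset\RR_m$, let $G_{m,K}$ be the Green's function of this chain killed on leaving $K$, with value $0$ if either argument is outside $K$. On $K\times K$ it is the inverse of the matrix $(I-q_m)_K$. Moreover $G_{m,K}\uparrow G_m$ as $K\uparrow\RR_m$.

We use the directed matrix-tree theorem in the following form. Suppose that arrows $a(x)$, $x\in K$, are chosen independently with laws $q(x,\cdot)$. Then the probability that they lead out of $K$ from every point is $\det(I-q)_K$.

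\begin{lemma}\label{Lem:wired}
For every flow $m$ there is a probability measure $\W_m$ on $\prod_x\sW_m(x)$, depending measurably on $m$, with the following properties.
\begin{itemize}
\item[(a)] If $f$ depends on finitely many words, then
\[
\sup\big\{|\W_{m,K}(f)-\W_m(f)|:\ K\hbox{ finite},\ B\cap\RR_m\subset K\subset\RR_m\big\}\to0
\]
as the finite set $B$ increases to $S$.
\item[(b)] Under $\W_m$, the path $(o,a(o),a(a(o)),\ldots)$ is distributed as the loop-erasure of the $q_m$-chain started at $o$.
\end{itemize}
\end{lemma}

\begin{proof}
If the words are chosen independently and uniformly, then the arrows are independent with laws $q_m(x,\cdot)$. The measure $\W_{m,K}$ is obtained by conditioning on an event that involves only the arrows, and whose probability is $\det(I-q_m)_K\neq0$. Given the arrows, the words are therefore independent and uniform subject to their last letters.

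Fix $A\subset K$ and points $y_x\in\RR_m$, $x\in A$. Let $q'$ be obtained from $q_m$ by replacing row $x$ with the point mass at $y_x$, for each $x\in A$. By the matrix-tree theorem,
\[
\W_{m,K}\big(a(x)=y_x,\ x\in A\big)=\frac{\det(I-q')_K}{\det(I-q_m)_K}\prod_{x\in A}q_m(x,y_x).
\]
The ratio is the determinant of $(I-q')_KG_{m,K}$. The rows of this matrix indexed by $K\setminus A$ are those of the identity, so the ratio equals
\[
\det\big[G_{m,K}(x,x')-G_{m,K}(y_x,x')\big]_{x,x'\in A}.
\]
Since $G_{m,K}$ is increasing in $K$ with finite limit $G_m$, the law of the words in $A$ converges in the sense of (a). The limits are consistent and are Borel functions of $m$. Kolmogorov's theorem now gives $\W_m$.

By Wilson's theorem \cite{W96}, under $\W_{m,K}$ the path of arrows from $o$ is distributed as the loop-erasure of the $q_m$-chain stopped on leaving $K$. The chain is transient, so any fixed number of initial steps of this loop-erasure agree, for large $K$, with those of the loop-erasure of the whole chain. This proves (b).
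\end{proof}

For reversible kernels, the law of the arrows is the oriented wired spanning forest of Benjamini et al.\ \cite{BLPS01}.

\section{Proofs of Theorems \ref{Th:DF}, \ref{Th:deFinetti} and \ref{Th:range}}

We first construct the random sets that replace cut times, and use them to find the conditional law of $X$. We then study the tour inside these sets in order to decide when it reads every letter.

\subsection{A stopping set}

Let words be given at the points of a set $U$, and let $\Lambda\subset U$ be finite. Define
\[
K(\Lambda)=\{x\in\Lambda:\hbox{ the past of $x$ is contained in }\Lambda\},
\]
where pasts are formed with the arrows issuing from $U$. This set increases with $\Lambda$.

\begin{lemma}\label{Lem:stop}
Suppose either that $U$ is finite and the words have law $\W_{m,U}$, or that $m$ is a flow, $U=\RR_m$ and the words have law $\W_m$. Then, conditionally on $K(\Lambda)=K$, the words $(w_x)_{x\in K}$ have law $\W_{m,K}$.
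\end{lemma}

\begin{proof}
Let $U$ be finite. The set $U\setminus K(\Lambda)$ consists of the points of $U$ that are reached from $U\setminus\Lambda$ by following zero or more arrows. Hence, for $K\subset\Lambda$, we have $K(\Lambda)=K$ if and only if
\begin{itemize}
\item[(1)] no arrow issuing from $U\setminus K$ points into $K$, and
\item[(2)] every point of $\Lambda\setminus K$ is reached from $U\setminus\Lambda$ along arrows issuing from $U\setminus K$.
\end{itemize}
Both conditions involve only the words in $U\setminus K$. Under (1), a cycle of arrows lies entirely in $K$ or entirely in $U\setminus K$. So the acyclic families on $U$ with $K(\Lambda)=K$ form a product set. One factor is the set of all acyclic families on $K$. The other is the set of acyclic families on $U\setminus K$ satisfying (1) and (2). The uniform distribution on this product has marginal $\W_{m,K}$.

Now let $m$ be a flow. By \eqref{Eq:flow}, the set
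\[
\Lambda^+=\Lambda\cup\{x:m(x,y)>0\hbox{ for some }y\in\Lambda\}
\]
is finite. If a path of arrows starts outside $\Lambda$ and ends in $\Lambda$, then its last point outside $\Lambda$ lies in $\Lambda^+$. Hence $K(\Lambda)$ is a function of the words in $\Lambda^+$, and it is the same function for all $U\supset\Lambda^+$. The assertion for $\W_m$ follows from the finite case and Lemma \ref{Lem:wired}(a).
\end{proof}

\subsection{The conditional law of the exit words}

\begin{proposition}\label{Prop:cond}
Let $X$ be transient and partially exchangeable, and let $w$ be its family of exit words. The conditional law of $w$ given $\sE$ is $\W_M$.
\end{proposition}

\begin{proof}
Fix nonrandom finite sets $A\subset B\subset\Lambda\subset S$, and a function $f$ of the words in $A$ with values in $[0,1]$. Let $\delta_B(m)\le1$ be the supremum in Lemma \ref{Lem:wired}(a). Consider the events
\[
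\begin{split}
D_n&=\{X_j\notin\Lambda\hbox{ for all }j\ge n\},\\
H&=\{\hbox{there are }i<j\hbox{ with }X_i\notin\Lambda\hbox{ and }X_j\in B\}.
\end{split}
\]
Note that $D_n$, $M$ and $\RR=\RR_M$ are $\sE_n$-measurable.

On $D_n$ we have $\Lambda\cap\RR\subset U_n$. Moreover, at each point of $\Lambda$, the arrays $M_n$ and $M$ have the same row, and the paths $(X_0,\ldots,X_n)$ and $X$ have the same exit word. On this event let $K=K(\Lambda\cap\RR)$, formed with the exit words of $(X_0,\ldots,X_n)$ on $U_n$. By Lemmas \ref{Lem:finite} and \ref{Lem:stop}, given $\sE_n$ and $K$ the words $(w_x)_{x\in K}$ have law $\W_{M_n,K}=\W_{M,K}$. Therefore
\begin{equation}\label{Eq:approx}
\big|\E\big(f(w)\mid\sE_n,K\big)-\W_M(f)\big|\le\delta_B(M)\qquad\hbox{on }D_n\cap\{K\supset B\cap\RR\}.
\end{equation}

Suppose that $D_n\setminus H$ occurs and $x\in B\cap\RR$. By \eqref{Eq:order}, applied to $(X_0,\ldots,X_n)$, every point in the past of $x$ is visited no later than the last visit to $x$. Since $H$ fails, such a point lies in $\Lambda$. Thus $K\supset B\cap\RR$ on $D_n\setminus H$.

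The variable $\W_M(f)$ is $\sE$-measurable and $\sE\subset\sE_n$. Hence \eqref{Eq:approx} and Jensen's inequality give
\[
\E\,\big|\E\big(f(w)\mid\sE\big)-\W_M(f)\big|\le\P(D_n^c)+\P(H)+\E\,\delta_B(M).
\]
Let $n\to\infty$; the first term tends to $0$ by transience. Next let $\Lambda\uparrow S$; the second term tends to $0$, because only finitely many points are seen before the last visit to $B$. Finally let $B\uparrow S$; the third term tends to $0$ by Lemma \ref{Lem:wired}(a) and bounded convergence. So $\E(f(w)\mid\sE)=\W_M(f)$ a.s., and a monotone class argument finishes the proof.
\end{proof}

\subsection{The tour in a finite set}

The bijection in the next proof is the rotor-router action on spanning trees \cite{HLMPPW08}, and part (a) is a directed version of an identity used in \cite{C19}. We give the full argument in the form that we need.

\begin{lemma}\label{Lem:rotor}
Let $m$ be a flow, let $K\subset\RR_m$ be finite, and let $o,y\in K$. Let $N(y)$ be the number of visits of the tour to $y$ before it first leaves $K$. Under $\W_{m,K}$,
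\begin{itemize}
\item[(a)] the mean of $N(y)$ is $G_{m,K}(o,y)$;
\item[(b)] the probability that the paths of arrows from $o$ and $y$ meet before leaving $K$ is at least the probability that $N(y)\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
Run the tour as follows: at $x$, jump to the first letter of the current word at $x$, and move that letter to the end of the word. This produces the same path, since there are at most $m(x)$ visits to $x$. For the same reason the tour leaves $K$ after finitely many steps. Stop at that moment and denote the resulting family of words by $w'$. We claim that $w\mapsto w'$ is a permutation of the acyclic families on $K$.

Let $x_0=o,x_1,\ldots$ be the positions of the tour, and consider the arrows of the current words at a time $t\ge1$. At a point of $V_t=\{x_0,\ldots,x_{t-1}\}$, the arrow records the most recent jump from that point. Hence
\begin{equation}\label{Eq:lead}
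\hbox{from any point of $V_t$, the arrows lead within $V_t$ to $x_{t-1}$, and then to $x_t$.}
\end{equation}
The arrows outside $V_t$ have not changed, so every cycle meets $V_t$. By \eqref{Eq:lead}, every cycle contains the arrow from $x_{t-1}$ to $x_t$. At the final time $x_t\notin K$, so $w'$ is acyclic.

We now recover $w$ from $w'$ by running the process backwards. The final position is the point at which the arrows of $w'$, followed from $o$, leave $K$. Suppose that we know the position $x_t$ and the current words at a time $t\ge1$. If there is a cycle, then it is unique and $x_{t-1}$ is the predecessor of $x_t$ on it. If there is none, then \eqref{Eq:lead} shows that $x_t\notin V_t$, and that $x_{t-1}$ is the predecessor of $x_t$ on the path of arrows from $o$. In both cases we find $x_{t-1}$, and we undo the step by moving the last letter of its word to the front. Time $0$ is recognized as the only time at which the position is $o$ and there is no cycle. Thus $w\mapsto w'$ is injective, which proves the claim. In particular, $w'$ has law $\W_{m,K}$.

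If $N(y)\ge1$, then by \eqref{Eq:lead} the arrows of $w'$ from $o$ and from $y$ meet before leaving $K$. This proves (b).

For $x,z\in K$, let $N(x,z)$ be the number of jumps from $x$ to $z$ before the tour leaves $K$, and put
\[
\psi_{x,z}(w)=\frac1{m(x)}\sum_{j=1}^{m(x)}j\,\I_{\{w_x(j)=z\}},
\]
where $w_x(j)$ is the $j$th letter of $w_x$. Moving the first letter of $w_x$ to the end changes $\psi_{x,z}$ by $\I_{\{w_x(1)=z\}}-q_m(x,z)$. Summing over the visits to $x$, we get
\[
\psi_{x,z}(w')-\psi_{x,z}(w)=N(x,z)-N(x)\,q_m(x,z).
\]
The left side has mean zero. Also $N(z)=\I_{\{z=o\}}+\sum_{x\in K}N(x,z)$. Hence the mean $u(z)$ of $N(z)$ satisfies
\[
u(z)=\I_{\{z=o\}}+\sum_{x\in K}u(x)\,q_m(x,z),\qquad z\in K.
\]
The unique solution of this system is $G_{m,K}(o,\cdot)$, which proves (a).
\end{proof}

\subsection{Complete tours}

Call the tour \emph{complete} if it reads every letter. Equivalently, it visits each $x$ exactly $m(x)$ times, or again, its transition counts are $m$.

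\begin{proposition}\label{Prop:complete}
A flow $m$ is admissible if and only if the tour is $\W_m$-a.s.\ complete. In that case, $\W_m$-a.s.\ the paths of arrows from any two points of $\RR_m$ merge.
\end{proposition}

\begin{proof}
If the tour is complete, then the given words are its exit words. By \eqref{Eq:order}, the past of $x$ is then contained in the finite set of points seen up to the last visit to $x$. So almost sure completeness implies (A2). We may therefore assume (A2), and must show that almost sure completeness is equivalent to (A1).

Take finite sets $\Lambda_j\uparrow\RR_m$ and put $K_j=K(\Lambda_j)$. By (A2), $K_j\uparrow\RR_m$ a.s. Let $N_j(y)$ be the number of visits of the tour to $y$ before it is first outside $K_j$. Then $N_j(y)$ increases to the total number $N_\infty(y)$ of visits to $y$. Given $K_j$, the variable $N_j(y)$ depends only on the words in $K_j$. Lemmas \ref{Lem:stop} and \ref{Lem:rotor}(a) give
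\[
\W_m\big(N_j(y)\big)=\W_m\big(G_{m,K_j}(o,y)\big);
\]
both integrands vanish when $o$ or $y$ is outside $K_j$. By monotone convergence,
\[
\W_m\big(N_\infty(y)\big)=G_m(o,y).
\]
Since $N_\infty(y)\le m(y)$, we have $N_\infty(y)=m(y)$ a.s.\ for all $y$ if and only if (A1) holds.

Finally let $m$ be admissible and $y\in\RR_m$. By Lemmas \ref{Lem:stop} and \ref{Lem:rotor}(b), the probability that the paths of arrows from $o$ and $y$ meet is at least $\W_m(N_j(y)\ge1)$, for every $j$. This tends to $1$ because the tour is complete. Two paths of arrows that meet coincide from then on, which proves the last assertion.
\end{proof}

\begin{lemma}\label{Lem:exch}
For every flow $m$, the law $\T_m$ is partially exchangeable.
\end{lemma}

\begin{proof}
Let $\pi$ and $\pi'$ be finite paths from $o$ with the same transition counts $c$ and hence the same endpoint $z$. We may assume $c\le m$, since otherwise both have probability zero. Let $K\subset\RR_m$ be a finite set containing their points. The tour begins with $\pi$ if and only if each $w_x$ has the exit word of $\pi$ at $x$ as a prefix. Replacing these prefixes by the exit words of $\pi'$ is a bijection between the families on $K$ whose tour begins with $\pi$ and those whose tour begins with $\pi'$. We show that it preserves acyclicity.

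Let $Z=\{x\in K:c(x)=m(x)\}$. For $x\in Z$,
\[
m(x)+\I_{\{x=z\}}=\I_{\{x=o\}}+\sum_yc(y,x)\le\I_{\{x=o\}}+\sum_ym(y,x)=m(x).
\]
Hence $z\notin Z$, and $c(y,x)=m(y,x)$ for all $y$ and all $x\in Z$. In other words, every letter belonging to $Z$ lies in one of the prefixes. For $y\in K\setminus Z$, the last letter of $w_y$ lies beyond the prefix. So the arrow at $y$ is not changed by the replacement, and does not point into $Z$. At the points of $Z$ the arrows record the last jumps of $\pi$, or of $\pi'$, and by \eqref{Eq:order} they form no cycle inside $Z$. Thus, before and after the replacement, the family is acyclic if and only if its restriction to $K\setminus Z$ is.

It follows that $\pi$ and $\pi'$ are equally likely under $\W_{m,K}$. Now let $K\uparrow\RR_m$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{Th:DF}]
Since $X$ is the tour of its exit words, Proposition \ref{Prop:cond} shows that the conditional law of $X$ given $\sE$ is $\T_M$. If $\{X\in\Gamma\}\in\sE$, then
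\[
\I_{\{X\in\Gamma\}}=\P(X\in\Gamma\mid\sE)=\T_M(\Gamma)\qquad\hbox{a.s.}
\]
The right side is a measurable function of $M$. The inclusion $\sigma(M)\subset\sE$ is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:deFinetti}]
We have just identified the conditional law in (i). Since $M$ is $\sE$-measurable, $\T_M$ is a.s.\ concentrated on paths with transition counts $M$. By Proposition \ref{Prop:complete}, $M$ is a.s.\ admissible.

If $m$ is admissible, then $\T_m$ is partially exchangeable by Lemma \ref{Lem:exch}, and $M=m$ holds $\T_m$-a.s.\ by Proposition \ref{Prop:complete}. Any partially exchangeable law under which $M=m$ a.s.\ is transient, so it equals $\T_m$ by (i). This proves (ii).

The admissible flows form the Borel set $\{m:\T_m(M=m)=1\}$. For a probability measure $\rho$ on this set, the law $\int\T_m\,\rho(dm)$ is transient and partially exchangeable, and under it $M$ has law $\rho$. So the map in the theorem is injective, and by (i) it is surjective. Being an affine bijection, it carries the point masses onto the extreme laws.
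\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:range}]
For the exit words of $X$, the path of arrows from $X_k$ is exactly $\LE(X_k,X_{k+1},\ldots)$. Given $M$, these words have law $\W_M$, and $M$ is admissible. Hence (i) follows from Proposition \ref{Prop:complete}, and (ii) from Lemma \ref{Lem:wired}(b).

For (iii), let $m$ be a flow satisfying (A1). For a finite set $K\subset\RR_m$ containing $o$, put $\phi_K(y)=G_{m,K}(o,y)/m(y)$, $y\in\RR_m$. This function vanishes outside $K$ and satisfies
\[
m(y)\phi_K(y)-\sum_xm(x,y)\phi_K(x)=\I_{\{y=o\}},\qquad y\in K.
\]
Multiply by $\phi_K(y)$ and sum over $y$. Together with \eqref{Eq:flow}, this gives
\begin{equation}\label{Eq:energy}
\begin{split}
&\sum_{x,y}m(x,y)\big(\phi_K(x)-\phi_K(y)\big)^2\\
&\qquad=2\sum_ym(y)\phi_K(y)^2-\phi_K(o)^2-2\sum_{x,y}m(x,y)\phi_K(x)\phi_K(y)\\
&\qquad=2\phi_K(o)-\phi_K(o)^2\le1 .
\end{split}
\end{equation}
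The left side is the Dirichlet energy of $\phi_K$ for the conductances $C(x,y)=m(x,y)+m(y,x)$. By (A1), $\phi_K\to1$ pointwise as $K\uparrow\RR_m$.

Suppose that this network is transient. By T.~Lyons' criterion (see \cite[Chapter 2]{LP16}), there is an antisymmetric function $\theta$ on its bonds with $\sum_y\theta(x,y)=\I_{\{x=o\}}$ and $\sum_{\{x,y\}}\theta(x,y)^2/C(x,y)<\infty$. Summation by parts gives
\[
\phi_K(o)=\sum_{\{x,y\}}\theta(x,y)\big(\phi_K(x)-\phi_K(y)\big).
\]
Choose a finite set of bonds outside which $\sum\theta^2/C\le1/4$. By the Cauchy--Schwarz inequality and \eqref{Eq:energy}, the bonds outside this set contribute at most $1/2$ to the sum. The contribution of the others tends to $0$ as $K\uparrow\RR_m$. This contradicts $\phi_K(o)\to1$, so the network is recurrent. Since $C\ge1$ on its bonds, Rayleigh monotonicity shows that the unweighted graph is recurrent too. Taking $m=M$ proves (iii).
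\end{proof}

\section{Proof of Theorem \ref{Th:RCM}}

No estimate on the environment is needed, because the results of Section 3 apply to every transient chain.

\begin{proof}[Proof of Theorem \ref{Th:RCM}]
Let $\rho$ and $\rho'$ be the laws of $M$ in the two environments. They are the images of $\P_0^\mu$ and $\P_0^{\mu'}$ under one map. By Theorem \ref{Th:deFinetti}, $\P_0^\mu$ and $\P_0^{\mu'}$ are in turn the images of $\rho$ and $\rho'$ under one kernel, namely $m\mapsto\T_m$. Neither operation increases total variation distance, which proves (i).

For (ii), let $F$ be $\dimh$ or $\dimp$. It is a bounded Borel function on subsets of $\Z^d$, and it is unchanged when finitely many points are added or removed \cite{BT92}. Put $Y=F(\LE(X))$ and $h(x)=\E_x^\mu\,Y$ for $x$ in the cluster of $0$. By Theorem \ref{Th:range}(i), from any starting point in this cluster,
\[
Y=F\big(\LE(X_n,X_{n+1},\ldots)\big)\qquad\hbox{a.s.\ for all }n.
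\]
The Markov property shows that $h$ is harmonic and that $\E_0^\mu(Y\mid X_0,\ldots,X_n)=h(X_n)$. Hence $h(X_n)\to Y$ a.s. Points of $\RR$ far from the origin are visited only at large times, so
\[
Y=\lim_{x\in\RR,\ |x|\to\infty}h(x),\qquad\P_0^\mu\hbox{-a.s.}
\]
The right side is a measurable function of $\RR$, and it is constant when $h$ is.
\end{proof}

\appendix
\section{Appendix: Proof of Lemma \ref{Lem:BEST}}

A path from $o$ is recovered from its exit words, so the map is injective. By \eqref{Eq:order}, the exit words are acyclic on $U$.

Conversely, take a family of words that is acyclic on $U$, so that from every point of $U$ the arrows lead to $z$. Run its tour until it arrives at a point with no unread letter. The number of visits to $x$ is at most
\[
\I_{\{x=o\}}+\sum_yc(y,x)=c(x)+\I_{\{x=z\}}.
\]
Hence the tour stops at $z$, and all letters of $w_z$ have then been read.

Let $c'(x,y)$ be the number of unread letters $y$ in $w_x$. The array $c'$ is the difference of the transition counts of two paths from $o$ to $z$. Therefore $\sum_yc'(x,y)=\sum_yc'(y,x)$ for every $x$. If the word at some $x\in U$ has an unread letter, then its last letter is unread. So $c'(x,a(x))>0$, and the word at $a(x)$ also has an unread letter. Following the arrows, we find an unread letter in $w_z$, a contradiction. Thus the tour reads every letter. It has transition counts $c$, and its exit words are the given family. \qed

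\begin{thebibliography}{99}

\bibitem{AEB51} T. van Aardenne-Ehrenfest and N. G. de Bruijn. Circuits and trees in oriented linear graphs. {\it Simon Stevin} {\bf 28} (1951), 203--217.

\bibitem{BT92} M. T. Barlow and S. J. Taylor. Defining fractal subsets of $\Z^d$. {\it Proc. London Math. Soc.} {\bf 64} (1992), 125--152.

\bibitem{BGL07} I. Benjamini, O. Gurel-Gurevich and R. Lyons. Recurrence of random walk traces. {\it Ann. Probab.} {\bf 35} (2007), 732--738.

\bibitem{BGS11} I. Benjamini, O. Gurel-Gurevich and O. Schramm. Cutpoints and resistance of random walk paths. {\it Ann. Probab.} {\bf 39} (2011), 1122--1136.

\bibitem{BLPS01} I. Benjamini, R. Lyons, Y. Peres and O. Schramm. Uniform spanning forests. {\it Ann. Probab.} {\bf 29} (2001), 1--65.

\bibitem{C19} S. H. Chan. Rotor walks on transient graphs and the wired spanning forest. {\it SIAM J. Discrete Math.} {\bf 33} (2019).

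\bibitem{C21} S. H. Chan. Infinite-step stationarity of rotor walk and the wired spanning forest. {\it Proc. Amer. Math. Soc.} {\bf 149} (2021).

\bibitem{DF80} P. Diaconis and D. Freedman. De Finetti's theorem for Markov chains. {\it Ann. Probab.} {\bf 8} (1980), 115--130.

\bibitem{HH23} N. Halberstam and T. Hutchcroft. Most transient random walks have infinitely many cut times. {\it Ann. Probab.} {\bf 51} (2023).

\bibitem{HLMPPW08} A. E. Holroyd, L. Levine, K. M\'esz\'aros, Y. Peres, J. Propp and D. B. Wilson. Chip-firing and rotor-routing on directed graphs. In {\it In and Out of Equilibrium 2}, Progr. Probab. {\bf 60}, Birkh\"auser, 2008, 331--364.

\bibitem{HN17} T. Hutchcroft and A. Nachmias. Indistinguishability of trees in uniform spanning forests. {\it Probab. Theory Related Fields} {\bf 168} (2017), 113--152.

\bibitem{JLP08} N. James, R. Lyons and Y. Peres. A transient Markov chain with finitely many cutpoints. In {\it Probability and Statistics: Essays in Honor of David A. Freedman}, IMS Collections {\bf 2}, 2008, 24--29.

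\bibitem{JP96} N. James and Y. Peres. Cutpoints and exchangeable events for random walks. {\it Teor. Veroyatnost. i Primenen.} {\bf 41} (1996), 854--868.

\bibitem{LP16} R. Lyons and Y. Peres. {\it Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{LPS03} R. Lyons, Y. Peres and O. Schramm. Markov chain intersections and the loop-erased walk. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 39} (2003), 779--791.

\bibitem{W55} P. Whittle. Some distribution and moment formulae for the Markov chain. {\it J. Roy. Statist. Soc. Ser. B} {\bf 17} (1955), 235--242.

\bibitem{W96} D. B. Wilson. Generating random spanning trees more quickly than the cover time. In {\it Proc. 28th ACM Symposium on the Theory of Computing}, 1996, 296--303.

\bibitem{XZ13} Y. Xiao and X. Zheng. Discrete fractal dimensions of the ranges of random walks in $\Z^d$ associate with random conductances. {\it Probab. Theory Related Fields} {\bf 156} (2013), 1--26. arXiv:1110.0581.

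\bibitem{Z84} A. Zaman. Urn models for Markov exchangeability. {\it Ann. Probab.} {\bf 12} (1984), 223--229.

\end{thebibliography}

\end{document}
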